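# Failure of unique continuation for sublinear Bellman equations in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a convex, positively homogeneous, uniformly elliptic operator $F$ on symmetric $3\times3$ matrices and a smooth nonzero solution of $F(D^2u)=0$ which vanishes in a half ball. The operator can be taken arbitrarily close to the Laplacian. Hence unique continuation holds for all uniformly elliptic Bellman equations with constant coefficients if and only if the dimension is at most two.

**Key words.** Bellman equation, sublinear operator, unique continuation, heteroclinic solution, fully nonlinear elliptic equation

**AMS subject classifications.** 35B60, 35J60, 93E20

## 1 Introduction

A solution of a linear elliptic equation with Lipschitz leading coefficients cannot vanish on an open subset of a domain without vanishing identically. In the plane, Bers and Nirenberg [2] obtained this property for measurable coefficients. In dimension three, Pliś [13] and Miller [10] showed that it can fail for Hölder coefficients. Their solutions pass through waves of increasing frequency, and the coefficients are adjusted from point to point to produce each change of frequency.

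For equations $F(D^2u)=0$ with $F(0)=0$, Armstrong and Silvestre [1] proved unique continuation when $F$ is $C^{1,1}$ near the origin. A parabolic counterpart is given in [14]. As pointed out in [1], this hypothesis excludes every nonlinear positively homogeneous operator, and Bellman–Isaacs equations were left open there. Recently Lu [8] used oscillations of Miller's type to obtain counterexamples for the Monge–Ampère equation. We have not found the question of [1] answered in the literature.

The homogeneous operators of stochastic control are the sublinear ones,
$$F(M)=\max_{A\in\mathcal A}\operatorname{tr}(AM),\tag{1.1}$$
with $\mathcal A$ a compact convex set of positive definite matrices. They arise from dynamic programming for controlled diffusions [7], and they generate Peng's $G$-Brownian motions [12]. By the Evans–Krylov theorem their solutions are $C^{2,\alpha}$.

We prove that unique continuation fails in this class, in the lowest possible dimension. For every $n\ge3$ and every neighbourhood of the identity matrix, there are a set $\mathcal A$ in that neighbourhood and a nonzero $C^\infty$ solution of $F(D^2u)=0$ in a ball which vanishes in half of the ball (Theorem 5.1). We do not decide the question for Pucci's operators themselves.

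Two difficulties are absent from the linear theory. First, one convex operator must produce infinitely many changes of frequency. We find an explicit operator with a heteroclinic solution that rotates a wave by $\pi/4$ and raises its frequency by a fixed factor. Second, the errors made in chaining such solutions must be absorbed into the operator, so they must be homogeneous functions of the Hessian. The normalized Hessian maps three dimensions into a four-dimensional sphere, and self-intersections are to be expected. We bend each wave slightly, locate the possible self-intersections, and move the errors away from them.

Our reduction on a cylinder is a version of the method of Kirchgässner [6] and Mielke [9]. Chains of heteroclinic orbits were used to transfer energy to high frequencies in [4]. Building an operator from the Hessians of a given function is the method of Nadirashvili and Vlăduţ [11].

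Section 2 introduces the operator and the linear estimates. The heteroclinic solution is obtained in Section 3, and the chain is built in Section 4. In Section 5 we remove the errors and prove the main result.

## 2 Preliminaries

We use the maximum principle, the Alexandrov–Bakelman–Pucci (ABP) estimate and the interior Schauder estimates [5]. We also use a standard consequence of the Calderón–Zygmund inequality: if measurable coefficients are uniformly close enough to the identity, then $W^{2,2}$ solutions of $a_{ij}Z_{ij}=0$ satisfy interior $W^{2,4}$ estimates.

The first lemma fixes three absolute constants.

**Lemma 2.1.** *There are $\Lambda,m_0>0$ with the following property. Let $0\in D\subset B_1\subset\mathbb R^3$ with $D$ open, let $\frac12I\le (a_{ij})\le2I$, and let $0\le\chi\le1$ with $|\{\chi\ne1\}\cap B_1|\le m_0$. If $w\in C^2(D)\cap C(\overline D)$ solves $a_{ij}w_{ij}-\Lambda\chi w=f$ and vanishes on $\partial D\cap B_1$, then*
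$$|w(0)|\le e^{-9}\sup|w|+C\sup|f|.$$

**Proof.** Let $\psi(p)=e^{10(|p|^2-1)}$ and choose $\Lambda$ with $a_{ij}\psi_{ij}\le\Lambda\psi$. Put $S=\sup|w|$. The function $v=\pm w-S\psi$ is nonpositive on $\partial D$, and
$$a_{ij}v_{ij}-\Lambda v\ge-|f|-\Lambda S\,1_{\{\chi\neq1\}}.$$
ABP gives $v(0)\le C\sup|f|+C\Lambda m_0^{1/3}S$. Take $m_0$ small. □

Fix $c_0>0$ so that the set $\{|\sin2x|<2c_0\}\subset\mathbb R^3$ has measure at most $m_0/2$ in every unit ball.

### 2.1 The operator

For a symmetric $3\times3$ matrix $M$, let $P(M)=(H,v)\in\mathbb R^5$, where $H$ is the upper $2\times2$ block and $v=(M_{13},M_{23})$. We use the norm $|P|^2=|H|^2+|v|^2$ and write $Pu=P(D^2u)$. Set
$$\zeta=H_{11}-H_{22}+2iH_{12},\qquad \nu=v_1+iv_2,\qquad Q=|\zeta|^2+|\nu|^2,$$
$$g(P)=|P|+\eta\,\chi_*\!\left(\frac{Q}{|P|^2}\right)\frac{\operatorname{Im}(\bar\zeta\nu^2)}{Q}.$$
Here $\chi_*$ is smooth, vanishes near $0$, and equals $1$ on $[1/10,\infty)$.

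The function $g$ is positively homogeneous of degree one, smooth away from $0$, and invariant under rotations about the third axis. We fix $\eta>0$ so small that $D^2g\ge\frac12$ on the tangent spaces of the unit sphere $S^4$. In particular $g$ is convex. Our first operator is
$$F_0(M)=\operatorname{tr}M+\varepsilon g(P(M)).$$

The number $\varepsilon>0$ is small compared with $\eta$ and $c_0$. Constants in terms written $O(\varepsilon)$, and the constants $c$, are independent of $\varepsilon$. Other constants may depend on $\varepsilon$ from Section 3 on.

For a unit vector $e\in\mathbb R^2$ let $P_e(\theta)=(-\cos\theta\;e\otimes e,\ \sin\theta\;e)$. Since $|P_e|=1$ and $\bar\zeta\nu^2$ is real at $P_e$, the wave
$$R(x,t)=e^{-t}(\cos x-\varepsilon)$$
solves $F_0(D^2R)=0$ in the variables $(x,y,t)$.

Let $e=(1,0)$, $e'=(1,1)/\sqrt2$ and $P^0=aP_e(\theta_1)+bP_{e'}(\theta_2)$. Denote the average over $\theta\in\mathbb T^2$ by $\langle\cdot\rangle$, and define
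$$m_1(a,b)=\langle g(P^0)\cos\theta_1\rangle/a,\qquad m_2(a,b)=\langle g(P^0)\cos\theta_2\rangle/b.$$

**Lemma 2.2.** *The functions $m_1,m_2$ are homogeneous of degree zero and smooth on $[0,\infty)^2\setminus\{0\}$, and $m_2-m_1\ge\eta/8$.*

**Proof.** Write $C_i=\cos\theta_i$, $S_i=\sin\theta_i$ and assume $a^2+b^2=1$. At $P^0$ we have
$$\zeta=-(aC_1+ibC_2),\qquad \nu=aS_1+be^{i\pi/4}S_2,\qquad Q=1+s,$$
where $s=\sqrt2\,abS_1S_2$. Since $|s|\le1/\sqrt2$ and $|P^0|^2\le2$, the vector $P^0$ never vanishes and $\chi_*=1$. Smoothness of $m_i$ follows by integrating by parts in $\theta_i$.

The term $|P^0|$ contributes nothing, as one sees by shifting both angles by $\pi$. Next,
$$\operatorname{Im}(\bar\zeta\nu^2)=ab\,\big[aC_2S_1^2-bC_1S_2^2+\sqrt2S_1S_2(bC_2-aC_1)\big].$$
Terms odd in $C_1$ or $C_2$ have average zero. Dropping them and then symmetrizing in the sign of $S_1$, we get
$$\frac{m_2-m_1}\eta=\left\langle\frac{a^2C_2^2S_1^2+b^2C_1^2S_2^2-s^2(C_1^2+C_2^2)}{1-s^2}\right\rangle\ge\frac14-\frac{a^2b^2}2\ge\frac18.\qquad\square$$

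### 2.2 Equations on a cylinder

Put
$$\mu=1+\eta\varepsilon/16,\qquad\gamma=\eta\varepsilon/32,\qquad \xi_1=e,\qquad\xi_2=\mu e'.$$
A function $Z(\theta,t)$ on $\mathbb T^2\times\mathbb R$ is regarded as a function of $(x,y,t)$ through $\theta_i=\xi_i\cdot(x,y)$.

Let $\mathcal R$ be the span of $\cos\theta_i,\sin\theta_i$, $i=1,2$, and let $Z^{\rm res}(t)$ be the orthogonal projection of $Z(\cdot,t)$ on $\mathcal R$. For $r\in\mathcal R$, let $H_sr$ be the harmonic function obtained by multiplying the $\theta_i$-part of $r$ by $e^{-|\xi_i|(t-s)}$. With $\mathcal C_t=\mathbb T^2\times(t-1,t+1)$, set
$$\|Z\|_{s,m}=\sup_t e^{t-s-|t-s|/10}\|Z\|_{H^m(\mathcal C_t)}.$$
We call $Z$ *tempered* if $\|Z\|_{s,2}<\infty$. This does not depend on $s$.

**Lemma 2.3.** *Let $L=\Delta+\varepsilon\,\mathbf c\cdot P$, where $\mathbf c$ is measurable and $|\mathbf c|\le\operatorname{Lip}g$. For small $\varepsilon$ the following hold.*

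*(i) For $s\in\mathbb R$ and $r\in\mathcal R$, each of the equations $LZ=0$ and $F_0(D^2Z)=0$ has exactly one tempered solution with $Z^{\rm res}(s)=r$. It satisfies $\|Z-H_sr\|_{s,2}=O(\varepsilon)|r|$.*

*(ii) For either sign, $L$ is invertible between the spaces with norms $\sup_te^{(1\pm1/10)t}\|\cdot\|_{H^m(\mathcal C_t)}$, $m=2$ and $m=0$.*

*(iii) If $r\ne0$, the nonlinear solution is smooth, $|PZ|\ge c|r|$ on $\mathcal C_s$, and the estimate in (i) holds in every $C^m(\mathcal C_s)$. The last assertion also holds for $LZ=0$ if $\mathbf c$ has bounded derivatives of all orders.*

**Proof.** For $\mu=1$ we have $|n_1\xi_1+n_2\xi_2|^2=n_1^2+n_2^2+\sqrt2n_1n_2$. It follows that, for small $\varepsilon$, the frequency $\lambda=|n_1\xi_1+n_2\xi_2|$ of every Fourier mode outside $\mathcal R$ lies outside $(0.8,1.2)$.

We solve $Z''-\lambda^2Z=f$ mode by mode.

- If $\lambda\ge1.2$, use the kernel $-e^{-\lambda|t-\tau|}/(2\lambda)$.
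- If $\lambda\le0.8$, use $\int_t^\infty\lambda^{-1}\sinh(\lambda(\tau-t))f(\tau)\,d\tau$, with the limiting kernel when $\lambda=0$.
- For the modes in $\mathcal R$, solve $Z'+\lambda Z=-\int_t^\infty e^{\lambda(t-\tau)}f(\tau)\,d\tau$ with $Z(s)=0$.

After multiplication by $e^{t-\tau}$, the first two kernels are bounded by $Ce^{-|t-\tau|/5}$. Together with local $H^2$ estimates, this gives a right inverse $\mathcal K_s$ of $\Delta$ with
$$\|\mathcal K_sf\|_{s,2}\le C\|f\|_{s,0},\qquad(\mathcal K_sf)^{\rm res}(s)=0,$$
where $C$ is absolute. The only tempered harmonic functions are the $H_sr$. Thus our equations are equivalent to
$$Z=H_sr-\varepsilon\mathcal K_s(\mathbf c\cdot PZ),\qquad Z=H_sr-\varepsilon\mathcal K_sg(PZ),$$
and (i) follows by contraction. For (ii), integrate the modes in $\mathcal R$ from $\pm\infty$ instead of from $s$, and use a Neumann series.

Difference quotients of the nonlinear solution solve equations of the form $LZ=0$. Hence the solution is bounded by $C|r|$ in $W^{3,4}\subset C^{2,1/4}$ near $t=s$. Interpolation with (i) shows that $(Z-H_sr)/|r|$ is small in $C^2$ there. Since $|PH_sr|\ge c|r|$, the vector $PZ$ stays away from the singularity of $g$, and Schauder estimates give (iii). The same argument applies at every $s$, because $Z^{\rm res}$ never vanishes, by uniqueness. □

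## 3 The heteroclinic solution

Write $\nabla\partial_y=(\partial_x\partial_y,\ \partial_y^2,\ \partial_t\partial_y)$. For a wave of unit frequency whose direction makes the angle $\pm\pi/4$ with the $x$-axis, this vector is a multiple of
$$S^\pm(\varphi)=\left(\mp\tfrac12\cos\varphi,\ -\tfrac12\cos\varphi,\ \pm\tfrac1{\sqrt2}\sin\varphi\right).$$
In this section, $O$-estimates on the cylinder also hold for all derivatives.

**Theorem 3.1.** *There is a smooth tempered solution $U$ of $F_0(D^2U)=0$, with $U^{\rm res}=a(t)\cos\theta_1+b(t)\cos\theta_2$ and $a,b>0$, which has the following properties. Put $\beta=\min(a/b,b/a)$.*

*(i) $a'/a$ and $b'/b$ are $-1+O(\varepsilon)$, and $(\log(b/a))'\ge\gamma$.*

*(ii) $PU=P^0+O(\varepsilon)(a+b)$, $\partial_{\theta_1}U=O(a)$ and $\partial_{\theta_2}U=O(b)$.*

*(iii) $U=R(\theta_1,t)+O(b)$ for $t\le0$, and $U=R(\theta_2,\mu t)+O(a)$ for $t\ge0$.*

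*(iv) For all $t$, $\nabla\partial_yU=b\,(S^+(\theta_2)+O(\varepsilon))$. As $t\to-\infty$, the quotient $e^t\nabla\partial_yU/\beta$ converges in $C^1$ to a function of $\theta$ equal to $S^+(\theta_2)+O(\varepsilon)$, and $\beta'/\beta$ has a nonzero limit. The same statements hold with $a$, $S^-(\theta_1)$ and $t\to+\infty$, in coordinates rotated by $\pi/4$ and dilated by $\mu$.*

**Proof.** Let $U$ be the tempered solution with $U^{\rm res}(0)=\cos\theta_1+\cos\theta_2$. The change $\theta\mapsto-\theta$ is a rotation by $\pi$, so $U$ is even by uniqueness. Hence $U^{\rm res}$ has the stated form.

*Step 1: the amplitudes.* The functions $\partial_{\theta_i}U$ are tempered solutions of the linearized equation. Their projections on $\mathcal R$ are $-a\sin\theta_1$ and $-b\sin\theta_2$. By uniqueness, $a$ and $b$ never vanish. Lemma 2.3(iii) gives, on $\mathcal C_s$,
$$\partial_{\theta_1}U=-a(s)\big(e^{-(t-s)}\sin\theta_1+O(\varepsilon)\big),\qquad
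\partial_{\theta_2}U=-b(s)\big(e^{-(t-s)}\sin\theta_2+O(\varepsilon)\big).\tag{3.1}$$
This and Lemma 2.3(iii) for $U$ itself prove (ii) and the first part of (i). They also prove the first part of (iv), since $\partial_y=(\mu/\sqrt2)\partial_{\theta_2}$.

Projecting the equation on $\cos\theta_1$ and integrating by parts, we get
$$a''-a=2\varepsilon\langle Dg(PU)\cdot P\partial_{\theta_1}U\,\sin\theta_1\rangle=-2\varepsilon a\,(m_1(a,b)+O(\varepsilon)).$$
Since $a$ decays at $+\infty$,
$$a'(t)+a(t)=2\varepsilon\int_t^\infty e^{t-\tau}a(\tau)(m_1+O(\varepsilon))\,d\tau.$$
Both $\log(e^ta)$ and $m_1(a,b)$ vary at rate $O(\varepsilon)$. Therefore
$$a'/a=-1+\varepsilon m_1+O(\varepsilon^2),\qquad\text{and likewise}\qquad b'/b=-\mu+\varepsilon m_2+O(\varepsilon^2).$$
Lemma 2.2 and the choice of $\mu$ complete the proof of (i).

*Step 2: the ends.* Let $s$ be very negative. The difference $U-e^sa(s)R(\theta_1,t)$ is a tempered solution of an equation $LZ=0$. Its projection at time $s$ is $b(s)\cos\theta_2$. By Lemma 2.3(i) and local Schauder estimates it is $O(b(s))$ on $\mathcal C_s$.

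In particular $(\log(e^ta))'=O(b/a)$. By (i), $e^ta$ tends to some $\kappa_1>0$ as $t\to-\infty$, and $U=\kappa_1R(\theta_1,t)+O(b)$. In the same way, $U=\kappa_2R(\theta_2,\mu t)+O(a)$ as $t\to+\infty$. Since $\mu\neq1$, a translation in $t$ and multiplication by a positive constant make $\kappa_1=\kappa_2=1$. This proves (iii).

*Step 3: the limit in (iv).* As $s\to-\infty$, the functions $\partial_{\theta_2}U(\theta,s+t)/b(s)$ are locally precompact in every $C^m$ and uniformly tempered. Every limit $Z$ solves the equation linearized at $R(\theta_1,t)$, with $Z^{\rm res}(0)=-\sin\theta_2$. Hence the limit is unique.

That linearized equation does not depend on $t$, and $Z^{\rm res}(t)$ is always a multiple of $\sin\theta_2$. By uniqueness, every translate of $Z$ in $t$ is a multiple of $Z$. Thus $Z=e^{-\lambda t}\Phi(\theta)$ for some $\lambda$. Together with (i) and (3.1), this gives (iv) at $-\infty$. The other end is treated identically. □

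We next solve the linearized equations. Let $L_U$ and $L_R$ denote the linearizations of $F_0(D^2\,\cdot\,)$ at $U$ and at $R$.

**Lemma 3.2.** *(i) There is a linear solution operator for $L_UW=f$ which maps $f=O(\sqrt{ab})$ to $W=O(\sqrt{ab})$.*

*(ii) There is a linear solution operator for $L_RW=f$, on functions of $(\theta_1,t)$, which maps $f=O(e^{-t})$ supported in an interval of length $T\ge1$ to $W=O(Te^{-t})$.*

**Proof.** (i) Four tempered solutions of $L_UZ=0$ are
$$Z_1=\partial_{\theta_1}U,\quad Z_2=(\partial_t+\mu)U,\quad Z_3=\partial_{\theta_2}U,\quad Z_4=(\partial_t+1)U.$$
By Theorem 3.1, $Z_1,Z_2=O(a)$ and $Z_3,Z_4=O(b)$. The determinant of the cosine coefficients of $Z_2,Z_4$ equals
$$(\mu-1)(ab'-a'b)\ge(\mu-1)\gamma ab.$$
So the projections of $Z_1/a,Z_2/a,Z_3/b,Z_4/b$ form a basis of $\mathcal R$, uniformly in $t$.

By a partition of unity write $f=\sum f_n$, with $f_n$ supported in $|t-n|\le1$. Put $d_n=\|f_n\|_{L^2}$. Lemma 2.3(ii) gives solutions $W_n^\pm$ of $L_UW=f_n$ with
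$$\|W_n^\pm\|_{H^2(\mathcal C_t)}\le Cd_ne^{-(1\pm1/10)(t-n)}.$$
Their difference is a tempered solution of the homogeneous equation. Hence $W_n^--W_n^+=Z_n^a+Z_n^b$, where $Z_n^a\in\operatorname{span}(Z_1,Z_2)$, $Z_n^b\in\operatorname{span}(Z_3,Z_4)$ and
$$Z_n^a=O(d_n\,a(t)/a(n)),\qquad Z_n^b=O(d_n\,b(t)/b(n)).$$
Set $W_n=W_n^++Z_n^a=W_n^--Z_n^b$. Use the first expression for $t\ge n$ and the second for $t\le n$. Since $d_n\le C\sqrt{ab}(n)$, Theorem 3.1(i) gives
$$\|W_n\|_{H^2(\mathcal C_t)}\le C\sqrt{ab}(t)\,e^{-\gamma|t-n|/2}.$$
Sum over $n$ and apply Schauder estimates.

(ii) Now $W_n^--W_n^+$ lies in the span of $R$ and $\partial_{\theta_1}R$. Thus each $W_n^+$ is $O(e^{-t})$ on the whole line, and there are $O(T)$ terms. □

## 4 The approximate cascade

From now on $\varepsilon$ is fixed. We take an integer $N\ge40$, specified in Section 5, and then a large integer $j_0$. Constants may depend on $N$, but never on $j$ or $j_0$.

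Points of space are written $p=(X,z)\in\mathbb R^2\times\mathbb R$. For $j\ge j_0$ set
$$k_j=\mu^j,\qquad e_j=(\cos\tfrac{j\pi}4,\ \sin\tfrac{j\pi}4),\qquad T_j=\frac{20N}{\gamma}\log k_j.$$
Let $z_{j_0}=0$, $\alpha_{j_0}=1$, and for $j>j_0$ let
$$z_j=z_{j-1}+T_j/k_j,\qquad\alpha_j=\alpha_{j-1}e^{-T_j}.$$
Then $z_j$ increases to a finite limit $z_\infty$. Put $\Omega=\{z<z_\infty\}$. *Layer $j$* is the set $z_{j-1}<z\le z_j$, and layer $j_0$ is the set $z\le0$.

In *frame $j$* we use the coordinates
$$(x,y,t)=k_j\,(X\cdot e_j,\ X\cdot e_j^\perp,\ z-z_j)$$
and divide all functions by $\alpha_j$. There we abbreviate
$$k=k_j,\qquad h=1/k,\qquad\delta=h^{20},\qquad\sigma=h^3.$$
For $j>j_0$, layer $j$ is $-T_j<t\le0$.

*Wave $j$* is $R(x,t)$ in frame $j$, and *transition $j$* is $U$ in frame $j$. By Theorem 3.1(iii) and the choice of $\alpha_j$, transition $j$ connects wave $j$ to wave $j+1$. At a point of layer $j$, let $\overline U$ be the transition at the nearer end of the layer. Let $\beta$ be its amplitude ratio, and let $\varphi$ be the phase of its wave other than wave $j$. Finally define
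$$J=y\big[(x+k^2)R_x-tR\big]+\sigma y^2R_x .$$

**Theorem 4.1.** *There is $u_0\in C^\infty(\Omega)$ for which the following estimates hold in layer $j$ and frame $j$, together with all derivatives.*

*(i) $u_0=\overline U+O(h^{17}e^{-t})$.*

*(ii) $F_0(D^2u_0)=O(h^Ne^{-t})$ for $|X|\le2$.*

*(iii) For $|X|\le2$ and $j>j_0$,*
$$u_0=\overline U+\delta(J+J_0+\sigma J_1)+O\big((h^{33}+h^{17}\beta^{1/2})e^{-t}\big).$$
*Here $J_0=O(k^3e^{-t})$ is independent of $y$, and $\partial_y^mJ_1=O(k^{3/2-m}e^{-t})$ for $m\geq0$.*

For the proof we treat the phases $\theta$ and the slow variable $X$ as independent. With $X$ written in the basis $e_j,e_j^\perp$, the horizontal gradient in frame $j$ acts as
$$\xi_1\partial_{\theta_1}+\xi_2\partial_{\theta_2}+h\nabla_X.$$
Write $\mathcal F$ for $F_0(D^2\,\cdot\,)$ acting in this way. In the polynomial factors of $J$ we read $(x,y)=kX$.

In the next two lemmas, $O$-estimates hold for all derivatives in $(\theta,t,X)$. Lemma 3.2 is applied with $X$ as a parameter. Before each application the source is cut off near the ends of the $t$-interval. Only a fixed number of applications occur, so we start with an interval longer by a fixed amount.

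**Lemma 4.2.** *For $j>j_0$ there is a function $V_j(\theta_1,t,X)$, defined for $-T_j-3\le t\le3$, with $V_j=R+O(h^{17}e^{-t})$. For $|X|\le2$ it satisfies*
$$V_j=R+\delta(J+J_0+\sigma J_1)+O(h^{33}e^{-t}),\qquad\mathcal F(V_j)=O(h^Ne^{-t}),$$
*with $J_0,J_1$ as in Theorem 4.1.*

**Proof.** We work on $|X|<3$. Let $\mathcal L$ be the linearization of $\mathcal F$ at $R$. It differs from $L_R$ by terms containing $h\nabla_X$.

Given $f=O(\lambda e^{-t})$, Lemma 3.2(ii) yields $W=O(\lambda T_je^{-t})$ with $\mathcal LW-f=O(\lambda hT_je^{-t})$. Since $T_j=O(k^{1/2})$, repeating this step solves $\mathcal LW=f$ up to any fixed power of $h$. The procedure preserves independence of $y$.

Translations and dilations preserve the equation. Hence $\mathcal L$ annihilates $R_x$ and $(x+k^2)R_x-tR$. It follows that
$$\mathcal LJ=f_0+\sigma f_1,$$
where $f_0=O(k^2e^{-t})$ is independent of $y$ and $f_1=O(ke^{-t})$. We obtain $J_0=O(k^3e^{-t})$, independent of $y$, and $J_1=O(k^{3/2}e^{-t})$, such that
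$$\mathcal L(J+J_0+\sigma J_1)=O(h^{14}e^{-t}).$$
Each $y$-derivative of $J_1$ gains a factor $h$.

The function $V=R+\delta(J+J_0+\sigma J_1)$ satisfies $V-R=O(h^{17}e^{-t})$ and $\mathcal F(V)=O(h^{34}e^{-t})$. Replace $V$ by $V-W$, where $L_RW=\mathcal F(V)$. By Taylor's formula, the residual gains a factor $hT_j$. After finitely many such steps it is $O(h^Ne^{-t})$, and the total change is $O(h^{33}e^{-t})$. Finally, multiply $V-R$ by a cutoff in $X$ which equals $1$ near $|X|\le2$ and is supported in $|X|<3$. □

Set $V_{j_0}=R$. In frame $j$, write $R_-,R_+$ for waves $j,j+1$, and $V_-,V_+$ for $V_j,V_{j+1}$. Let $\chi_-(t)$ be a cutoff equal to $1$ for $t\le-1$ and to $0$ for $t\ge1$, and let $\chi_+=1-\chi_-$.

**Lemma 4.3.** *For $|t|\le T_j/2$ there is a function*
$$U_j=U+\sum_\pm\chi_\pm(V_\pm-R_\pm)+O(h^{17}\sqrt{ab})$$
*with $\mathcal F(U_j)=\sum_\pm\chi_\pm\mathcal F(V_\pm)+O(h^N\sqrt{ab})$.*

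**Proof.** For a function $Y$ put $E(Y)=\mathcal F(Y)-\sum_\pm\chi_\pm\mathcal F(V_\pm)$. Start with $Y=U+\sum_\pm\chi_\pm(V_\pm-R_\pm)$.

On a bounded $t$-interval, $E(Y)=O(h^{17})$. For large $|t|$, with the corresponding sign,
$$E(Y)=\mathcal F(U+V_\pm-R_\pm)-\mathcal F(V_\pm)-\mathcal F(U)+\mathcal F(R_\pm).$$
This is a second difference, so it is $O(h^{17}\min(a,b))$. Thus $E(Y)=O(h^{17}\sqrt{ab})$ everywhere.

Replace $Y$ by $Y-W$, where $L_UW=E(Y)$ is solved by Lemma 3.2(i). Since $Y-U=O(h^{17}(a+b))$, and each slow derivative carries a factor $h$, the function $E(Y)$ gains a factor $h$. Repeat this finitely many times. □

We can now assemble the pieces.

**Proof of Theorem 4.1.** In layer $j$, use $U_j$ for $-T_j/4\le t\le0$, use $U_{j-1}$ for $t\le-3T_j/4$, and use $V_j$ in between. Interpolate on two intervals of unit length. In layer $j_0$, use $R$ for all $t\le-T_{j_0}/4-1$.

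On the interpolation intervals, the functions being joined differ by $O(\beta^{1/2}e^{-t})$. Theorem 3.1(i) and the choice of $T_j$ give $\beta^{1/2}=O(h^N)$ there and throughout the middle of the layer. Now substitute the actual phases for $\theta$. All three assertions follow from Lemmas 4.2 and 4.3. □

## 5 The counterexample

The main result of the paper is the following.

**Theorem 5.1.** *Let $n\ge3$ and $0<\kappa<1$. There are a compact convex set $\mathcal A$ of symmetric matrices satisfying $(1-\kappa)I\le A\le(1+\kappa)I$, and a function $u\in C^\infty(B_1)$, such that*
$$\max_{A\in\mathcal A}\operatorname{tr}(AD^2u)=0\quad\text{in }B_1\subset\mathbb R^n,\qquad u=0\quad\text{in }B_1\cap\{x_3\ge0\},$$
*and $u$ is not identically zero in any neighbourhood of the origin.*

*For $n\le2$, a viscosity solution of a uniformly elliptic equation $F(D^2u)=0$ of type (1.1) in a domain vanishes identically if it vanishes on a nonempty open subset.*

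We first single out the points at which no error may be left. Let $K=31/\gamma$ and
$$I_j=\{(X,z):\ k_j|z-z_j|\le K\log k_j\}.$$
In layer $j$, outside these slabs and also within unit distance of their complement, we have $\beta\le h^{30}$.

In frame $j$ define
$$\mathbf s(x,\varphi,t)=e^t\nabla\partial_y\overline U,\qquad N_1(x)=(-\cos x,0,\sin x),\qquad N_2(x)=(\sin x,0,\cos x-\varepsilon).$$
Let $\ell_1,\ell_2,\ell_3$ be the basis dual to $N_1,N_2,(0,1,0)$.

For $j>j_0$, let $\mathcal B_j$ be the set of points $(x,y,t)$ of layer $j$ with $|\sin2x|\ge c_0$ for which
$$\big|\mathbf s(x,\varphi',t')-\delta\big(2\pi l\,N_1(x)+(t-t')N_2(x)\big)\big|\le\delta h^{3/2}\tag{5.1}$$
for some integer $l$ with $0<|l|\le k$, some $\varphi'$, and some $t'$ in the layer with $\beta(t')\le h^{10}$. Put $\mathcal B_{j_0}=\emptyset$.

**Lemma 5.2.** *If $|\sin2x|\ge c_0/2$ and $\beta(t')\le h^{10}$, then $|\ell_1\mathbf s|+|\ell_3\mathbf s|$ at $(x,\varphi',t')$ is comparable to $\beta(t')$. In frame $j$, the $h^3$-neighbourhood of $\mathcal B_j$ has measure $O(h^{1/2})$ in every unit ball.*

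**Proof.** Fix $x$ and one half of the layer, and consider $\omega(\varphi',t')=\ell_1\mathbf s+i\ell_3\mathbf s$. Up to $O(\varepsilon)$,
$$\ell_1S^\pm=\pm\left(\tfrac12\cos x\cos\varphi'+\tfrac1{\sqrt2}\sin x\sin\varphi'\right),\qquad\ell_3S^\pm=-\tfrac12\cos\varphi'.$$
This linear map of $(\cos\varphi',\sin\varphi')$ has determinant of modulus $|\sin x|/(2\sqrt2)\ge c\,c_0$.

By Theorem 3.1(iv), $|\omega|$ is comparable to $\beta$. Moreover, the derivative of $\log\omega$ is uniformly close to that of a map
$$(\varphi',t')\mapsto\lambda t'+\log\omega_\infty(\varphi'),$$
where $\lambda$ is real and nonzero and $\arg\omega_\infty$ is a diffeomorphism of the circle. This map is bi-Lipschitz between cylinders. Hence so is $\log\omega$ on the range considered, uniformly in $x$ and $j$.

In particular, (5.1) forces $\beta(t')\le C\delta|l|$. Moving $(x,t)$ by $h^3$ therefore changes the left side of (5.1) by $O(\delta h^2)$. So points of the $h^3$-neighbourhood satisfy (5.1) with twice the right side.

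Fix $l$ as well. Any solution of this relaxed inequality has
$$\omega=2\pi\delta l\,\big(1+O(h^{3/2}/|l|)\big).$$
This determines $(\varphi',t')$ up to $O(h^{3/2}/|l|)$, and hence determines $\mathbf s$ up to $O(\delta h^{3/2})$. Applying $\ell_2$, we find that $t$ is determined up to $O(h^{3/2})$.

There are $O(k)$ choices of $l$ and two halves of the layer. Thus for each $(x,y)$ the possible values of $t$ have measure $O(h^{1/2})$. □

In layer $j$ choose a smooth function $0\le\chi_j\le1$ whose support is disjoint from
$$\mathcal B_j\cup\{|\sin2x|<c_0\}\cup I_{j-1}\cup I_j,$$
where $I_{j_0-1}=\emptyset$. We require that $\chi_j=1$ outside the $h^3$-neighbourhood of this set, and that its derivatives of order $m$ in frame $j$ are $O(h^{-3m})$. Define the potential $q=\Lambda k_j^2\chi_j$ in layer $j$.

**Lemma 5.3.** *For a suitable $N$ and all large $j_0$, there is $w\in C^\infty(\Omega)$ such that $u=u_0+w$ satisfies*
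$$F_0(D^2u)=qw\qquad\text{for }|X|\le1,$$
*and $w=O(h^{110}e^{-t})$ in $C^{4}$ in layer $j$ and frame $j$. Extended by zero for $z\ge z_\infty$, the function $u$ is $C^\infty$.*

**Proof.** Let $L$ be the linearization at $u_0$, and let $\rho=\alpha_je^{-t}$ in layer $j$. Write $\|f\|_{m,M}$ for the least constant bounding the $C^{m,1/2}$ norms of $f$ on unit balls of frame $j$, centred in layer $j$, by $h^Me^{-t}$, for all $j$. We claim that $(L-q)w=f$ has a solution, linear in $f$, with
$$\|w\|_{4,N-C_1}\le C\|h^2f\|_{2,N},\qquad C_1=3K+13.\tag{5.2}$$
Here $h^2f$ is the right side as expressed in frame $j$. The exponent $C_1$ does not depend on $N$.

Normalize $\|h^2f\|_{2,N}=1$. Enlarge $I_j$ by $3/k_j$ on each side, to obtain $I_j^+$. Define a continuous weight $\varpi(z)$ as follows.

- On $I_j^+$ it equals the constant $k_j^{1-N}\max_{I_j^+}\rho$.
- Between consecutive slabs, $\log\varpi$ is affine.
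- Below the first slab, $\varpi=k_{j_0}^{1-N}\rho$.

The length $T_j$ is much larger than $K\log k_j$. Therefore, in layer $j$,
$$|(\log\varpi)'|\le2k,\qquad C^{-1}h^{N-1}\rho\le\varpi\le Ch^{N-1-3K}\rho.$$

Solve the Dirichlet problem with zero boundary data on a smooth domain compactly contained in $\Omega$, and let $S=\sup|w|/\varpi$. Consider a point outside the interiors of the $I_j^+$. By Lemma 5.2 and the choice of $c_0$, Lemma 2.1 applies on the unit ball of its frame. It gives $|w|/\varpi\le S/2+C$ at that point.

On $I_j^+$, use the maximum principle with a quadratic barrier in $z$. It gives
$$\sup_{I_j^+}|w|\le\sup_{\partial I_j^+}|w|+C(\log k)^2h\,\varpi.$$
Since $\varpi$ is constant on $I_j^+$, we obtain $S\le S/2+C$.

Now exhaust $\Omega$. The same estimate shows that the limit is the only solution with $w/\varpi$ bounded, so it depends linearly on $f$. Interior estimates, with the bounds for $\chi_j$, lose at most a factor $h^{-12}$ in $C^{4,1/2}$. This proves (5.2).

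Let $\chi_0(X)$ equal $1$ for $|X|\le1$ and be supported in $|X|<2$. We solve
$$F_0(D^2(u_0+w))-F_0(D^2u_0)-qw=-\chi_0F_0(D^2u_0).$$
In frame $j$, the right side is $O(h^Ne^{-t})$. Also $|Pu_0|\ge C^{-1}e^{-t}$, so the nonlinear remainder is quadratic. On a ball of fixed radius in the norm $\|\cdot\|_{4,N-C_1}$ it is $O(h^{2N-2C_1}e^{-t})$.

Take $N\ge2C_1+110$. For large $j_0$, the contraction principle gives a solution in such a ball.

By Schauder estimates, each derivative of $u$ is bounded in layer $j$ by $\rho$ times a fixed power of $k_j$. Since $\rho\le\alpha_{j-1}\le e^{-(T_{j_0+1}+\dots+T_{j-1})}$, and the exponent is quadratic in $j$, all derivatives tend to zero as $z\uparrow z_\infty$. □

It remains to show that the error $qw$ is a function of the normalized Hessian
$$\Psi=Pu/|Pu|:\ \Omega\to S^4.$$
Put $z_*=z_{j_0+1}$ and, for $j\ge j_0+2$, let $\mathcal Z_j=\operatorname{supp}\chi_j\cap\{|X|\le1\}$.

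**Lemma 5.4.** *If $p\in\mathcal Z_j$ and $p'\in\{|X|<2,\ z_*<z<z_\infty\}$, then*
$$|\Psi(p)-\Psi(p')|\ge k_j^{-24}\min(1,\ k_j|p-p'|).$$

**Proof.** We may assume $|\Psi(p)-\Psi(p')|\le k_j^{-24}$. Below, $o(\cdot)$ refers to $j_0\to\infty$.

*Step 1: coordinates near a wave.* In the frame of a layer put
$$m=-u_{xx}+iu_{xt},\qquad\vartheta=\arg m,\qquad\mathbf n=\nabla\partial_yu/|m|.$$
The pair $(\vartheta,\mathbf n)$ is a smooth coordinate system on $S^4$ near the circle traced by the wave. For $R$ itself, $m=e^{-t+ix}$ and $\mathbf n=0$.

Direct differentiation gives
$$\mathbf m:=e^t\nabla\partial_yJ=(x+k^2+2\sigma y)N_1(x)+(t-1)N_2(x)-(0,2\sigma\sin x,0).$$
Where $\beta$ is small, Theorem 4.1(iii) and Lemma 5.3 yield
$$\vartheta=x+O(h^{17}+\beta),\qquad
\mathbf n=\delta\mathbf m+\mathbf s+\delta\sigma\mathbf r+O(h^{33}+h^{17}\beta^{1/2}+\beta^2).\tag{5.3}$$
Here $\mathbf r=e^t\nabla\partial_yJ_1$ is $O(k^{1/2})$, and $\partial_y\mathbf r=O(k^{-1/2})$. These estimates also hold after one differentiation. Note that $J_0$ contributes nothing to $\nabla\partial_yu$.

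*Step 2: the point $p'$ lies in layer $j$.* We have $\Psi(p)=P_{e_j}(x)+o(1)$ and $|\cos x|\ge c_0/2$. By Theorem 3.1(ii), $\Psi(p')$ is within $O(\varepsilon)+o(1)$ of the space spanned by the vectors $P_e(\theta)$ of the two waves in the nearest transition.

For three pairwise nonparallel directions, the matrices $e\otimes e$ are linearly independent. Only finitely many directions occur, and $\varepsilon\ll c_0$. Hence one of these two waves, say wave $i$, has $e_i=\pm e_j$.

In frame $i$, the vector $\nabla\partial_yu/|Pu|$ is $O(k_j^{-18})$ at $p$, and therefore also at $p'$. By Theorem 3.1(iv), the other wave has relative amplitude $O(k_j^{-18}+k_i^{-17})$ at $p'$. Thus $p'$ lies in layer $i$, and $\beta':=\beta(p')=o(1)$.

Put $Q_i=k_i^{-18}$. Use (5.3) and the inequality $h^{17}\beta^{1/2}\le h\beta+h^{33}$. In frame $i$, with $\vartheta=\vartheta(p)$, we get
$$\mathbf n(p)=Q_jN_1(\vartheta)+o(Q_j),$$
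$$\mathbf n(p')=Q_iN_1(\vartheta)+\beta'\big(S^\pm(\varphi')+O(\varepsilon)\big)+o(Q_i+\beta').$$
If $e_i=-e_j$, we have used that rotation by $\pi$ changes the signs of $\vartheta$ and of the last component of $\mathbf n$, which preserves the first formula.

The vector $S^\pm$ lies in the plane $\{n_1=\pm n_2\}$ and has length $1/\sqrt2$. The distance from $N_1(\vartheta)$ to that plane is $|\cos\vartheta|/\sqrt2\ge c\,c_0$. Therefore
$$c\,c_0\big(|Q_i-Q_j|+\beta'\big)\le o(Q_i+Q_j+\beta').$$
The sequence $Q_i$ is geometric with a fixed ratio. So $i=j$ and $\beta'\le h^{18}$.

*Step 3: the values of $x$ and $t$ almost agree.* Write $p=(x,y,t)$ and $p'=(x',y',t')$ in frame $j$. The first formula in (5.3) gives
$$x-x'=2\pi l+O(h^{17})$$
for an integer $l$ with $|l|\le k$. Since $\beta(p)\le h^{30}$ and $\sigma y,\sigma y'=O(h^2)$, the second formula gives
$$\mathbf s(x,\varphi',t')=\delta\big(2\pi l\,N_1(x)+(t-t')N_2(x)\big)+O(\delta h^2).$$
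As $p\notin\mathcal B_j$, we must have $l=0$. Applying $\ell_1,\ell_3$ and Lemma 5.2, we get $\beta'=O(\delta h^2)$. Applying $\ell_2$ then gives $t-t'=O(h^2)$. Consequently $\beta\le h^{30}$ on the whole segment from $p$ to $p'$.

*Step 4: the Lipschitz bound.* Let $[\,\cdot\,]$ denote the difference of the values at $p$ and $p'$, and put $d=|[x]|+|[y]|+|[t]|$. Integrating the differentiated form of (5.3) along the segment, we obtain
$$|[x]|\le|[\vartheta]|+Ch^{17}d$$
and
$$[\mathbf n]=\delta\big(2\sigma[y]N_1(x)+[t]N_2(x)\big)+O\big(h^{18}|[x]|+\delta\sigma k^{1/2}|[t]|+\delta\sigma k^{-1/2}|[y]|+h^{30}d\big).$$
The vectors $N_1,N_2$ are uniformly independent, and $\delta\sigma=h^{23}$. Absorbing the smaller terms gives
$$h^{23}d\le C\big(|[\mathbf n]|+|[\vartheta]|\big)\le C|\Psi(p)-\Psi(p')|.$$
This proves the lemma for large $j_0$. □

The error can now be absorbed into the operator.

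**Proof of Theorem 5.1.** Let $D=\{|X|<1,\ z_*<z<z_\infty\}$ and $E=qw/|Pu|$. In layer $j$ and frame $j$, Lemma 5.3 gives $E=O(h^{104})$ in $C^2$. The map $\Psi$ is bounded in $C^2$ there.

Fix $p\in\mathcal Z_j$. By Lemma 5.4, the differential of $\Psi$ at $p$, in frame $j$, expands all vectors by a factor of at least $h^{24}$. Let $\pi_p$ be the orthogonal projection onto its image.

By the inverse function theorem, $\pi_p(\Psi-\Psi(p))$ is injective on a ball of radius $C^{-1}h^{24}$ about $p$. Its inverse $\phi_p$ is defined on a ball of radius $C^{-1}h^{48}$. The first and second derivatives of $\phi_p$ are $O(h^{-24})$ and $O(h^{-72})$.

For $\omega\in S^4$ with $|\omega-\Psi(p)|<h^{49}$, set
$$E_p(\omega)=E\big(\phi_p(\pi_p(\omega-\Psi(p)))\big).$$
Suppose that $\omega=\Psi(p')$ for some $p'\in D$. By Lemma 5.4, $p'$ is within $h^{25}$ of $p$ in frame $j$. Hence $p'$ lies in layer $j$, and $E_p(\Psi(p'))=E(p')$.

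Cover $\Psi(\mathcal Z_j)$ by such balls, with centres $\Psi(p_r)$ and bounded overlap. Choose smooth functions $\psi_r$ supported in them, with $\sum_r\psi_r=1$ on $\Psi(\mathcal Z_j)$ and $\|\psi_r\|_{C^m}\le Ch^{-49m}$ for $m\le2$. Define
$$G_j=\sum_r\psi_rE_{p_r}.$$
Then $\|G_j\|_{C^2(S^4)}\le Ch^{6}$. On $D$, the function $G_j\circ\Psi$ equals $E$ in layer $j$ and vanishes in all other layers. Here we use that, in $D$ and layer $j$, $E$ vanishes outside $\mathcal Z_j$.

The series $G=\sum_{j\ge j_0+2}G_j$ converges in $C^2(S^4)$, and its norm tends to zero as $j_0\to\infty$. Put
$$\tilde g(P)=\varepsilon g(P)-|P|\,G(P/|P|),\qquad F(M)=\operatorname{tr}M+\tilde g(P(M)),$$
with $\tilde g(0)=0$.

Recall that $D^2g\ge\frac12$ on the tangent spaces of $S^4$. For large $j_0$, the function $\tilde g$ is therefore convex, positively homogeneous of degree one, and Lipschitz with constant $O(\varepsilon)$. So $F$ has the form (1.1), where $\mathcal A=\partial F(0)$ lies within $O(\varepsilon)$ of $I$. In $D$,
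$$F(D^2u)=qw-|Pu|\,E=0.$$
The equation also holds for $z\ge z_\infty$, where $u=0$. Since $Pu\ne0$ in $D$, the function $u$ does not vanish on any open subset of $D$.

Restrict $u$ to a small ball centred at $(0,z_\infty)$ and rescale. For $\varepsilon$ small in terms of $\kappa$, this proves the theorem for $n=3$. For $n>3$, keep the same function and add $M_{44}+\dots+M_{nn}$ to the operator.

Finally let $n=2$. A viscosity solution is $C^{2,\alpha}$ by the Evans–Krylov theorem [3]. It therefore solves a linear uniformly elliptic equation $a_{ij}u_{ij}=0$ with measurable coefficients. By the representation theorem of [2], $u_{x_1}-iu_{x_2}$ is a holomorphic function composed with a homeomorphism. If it vanishes on an open set, it vanishes identically, and then so does $u$. For $n=1$ all solutions are affine. □

**Remark 5.5.** Replacing $u$ by $-u$ gives the same counterexample for the concave operator $\min_{A\in\mathcal A}\operatorname{tr}(AM)$. The example also shows that the hypothesis $F\in C^{1,1}$ near the origin in [1] cannot be replaced by convexity, homogeneity and closeness to the Laplacian, even when the solution is smooth.

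## References

[1] S. N. Armstrong and L. Silvestre, Unique continuation for fully nonlinear elliptic equations, *Math. Res. Lett.* 18 (2011), 921–926.

[2] L. Bers and L. Nirenberg, On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications, in *Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954)*, Cremonese, Rome, 1955, 111–140.

[3] L. A. Caffarelli and X. Cabré, *Fully Nonlinear Elliptic Equations*, American Mathematical Society, 1995.

[4] J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation, *Invent. Math.* 181 (2010), 39–113.

[5] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[6] K. Kirchgässner, Wave-solutions of reversible systems and applications, *J. Differential Equations* 45 (1982), 113–127.

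[7] N. V. Krylov, *Controlled Diffusion Processes*, Springer, 1980.

[8] X. Lu, Sharp unique continuation for the Monge–Ampère equation, arXiv:2611.30834.

[9] A. Mielke, Reduction of quasilinear elliptic equations in cylindrical domains with applications, *Math. Methods Appl. Sci.* 10 (1988), 51–66.

[10] K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients, *Arch. Rational Mech. Anal.* 54 (1974), 105–117.

[11] N. Nadirashvili and S. Vlăduţ, Nonclassical solutions of fully nonlinear elliptic equations, *Geom. Funct. Anal.* 17 (2007), 1283–1296.

[12] S. Peng, *Nonlinear Expectations and Stochastic Calculus under Uncertainty*, Springer, 2019.

[13] A. Pliś, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, *Bull. Acad. Polon. Sci.* 11 (1963), 95–100.

[14] Space-like strong unique continuation for fully nonlinear parabolic equations, preprint, arXiv:2612.08587.
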